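\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wt}{\widetilde}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title{Shafarevich varieties that are not projective}
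\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension at least two, we construct a smooth complex projective variety whose universal cover is holomorphically convex and whose Shafarevich variety is not projective. From dimension three on, this Shafarevich variety is not Kähler either.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety whose universal cover $\wt X$ is holomorphically convex. Dividing the Cartan--Remmert reduction of $\wt X$ by $\pi_1(X)$ gives a compact normal complex space $\Sh(X)$, the \emph{Shafarevich variety}, together with a holomorphic map $X\to\Sh(X)$. This map contracts a connected subvariety exactly when its fundamental group has finite image in $\pi_1(X)$. The space $\Sh(X)$ is Moishezon, and a basic question is whether it is projective. In other words, does the analytic property conjectured by Shafarevich imply its algebro-geometric counterpart, the existence of a Shafarevich morphism of projective varieties (see \cite{Kol93,Kol95})? The main known results are the following.

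\begin{enumerate}
\item \textit{Arbitrary fundamental group}: Campana \cite{Cam} and Kollár \cite{Kol93} constructed a rational map to a projective variety that has the required property for subvarieties through a very general point.

\item \textit{Nilpotent fundamental group}: Katzarkov \cite{Kat} proved that $\wt X$ is holomorphically convex. Here $\Sh(X)$ is the Stein factorization of the Albanese map, so it is projective.

\item \textit{Reductive linear fundamental group}: Eyssidieux \cite{Eys} proved that $\wt X$ is holomorphically convex and $\Sh(X)$ is projective, following work of Katzarkov--Ramachandran \cite{KR} on surfaces.

\item \textit{Linear fundamental group}: Holomorphic convexity is due to Eyssidieux, Katzarkov, Pantev, and Ramachandran \cite{EKPR}. Bakker, Brunebarbe, and Tsimerman \cite{BBT} prove algebraicity of the Shafarevich morphisms of linear representations in the quasiprojective setting.
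\end{enumerate}

As far as we know, the question has remained open beyond the linear case. We show that the answer is negative in every dimension where it could be.

\begin{thm}\label{thm:Main}
For each $d\ge 2$, there is a smooth complex projective variety $X$ of dimension $d$ with ample canonical divisor such that:
\begin{enumerate}
\item the universal cover of $X$ is holomorphically convex;
\item $X\to\Sh(X)$ contracts one connected curve and is an isomorphism elsewhere;
\item $\Sh(X)$ is not the analytic space of any algebraic variety, and in particular is not projective;
\item if $d\ge 3$, then $\Sh(X)$ contains an irreducible compact curve whose class in $H_2(\Sh(X),\QQ)$ is zero, so $\Sh(X)$ is not Kähler.
\end{enumerate}
\end{thm}

In particular, a compact normal Moishezon space with Stein universal cover need not be Kähler.

The construction starts from a quotient $M$ of the ball $\BB^3$ by an arithmetic lattice $\Gamma$, described in \S\ref{sec:Ball}. This threefold has a $2$-adic uniformization, which forces $b_2(M)=1$. It also contains a totally geodesic rational curve $R$ through four isolated singular points, and we can give $R$ as wide a collar as we like. Resolving the four points kills the orbifold group $\Delta$ of $R$. In \S\ref{sec:Quotient} we use the collar to show that $\Gamma/\langle\langle\Delta\rangle\rangle$ is still infinite. A cyclic branched cover then gives a smooth threefold $W$ in which a curve $E$ with infinite image in $\pi_1(W)$ is numerically a combination of curves with trivial image.

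In \S\ref{sec:CI} we take $X$ to be a complete intersection in $W\times\PP^r\times A$, with $A$ an abelian variety. We arrange that the only positive-dimensional fiber of $X\to A$ is a curve $Z\cup E$ built from the curves above. The Shafarevich map must contract $Z$ and not $E$, which no morphism of algebraic varieties can do. Parts (1) and (2) of Theorem \ref{thm:Main} are Proposition \ref{prop:Convex}, and parts (3) and (4) are Proposition \ref{prop:NotAlg}. The Steinness criterion that we need is proved in Appendix A.

Several of these steps have precedents. Imposing relations that make the groups of certain curves finite while the ambient group stays infinite goes back to Bogomolov and Katzarkov \cite{BK}. Our quotient of $\Gamma$ is related to the fillings of Fujiwara and Manning \cite{FM}, and we control it with the rotating families of Dahmani, Guirardel, and Osin \cite{DGO}. Applying the Lefschetz theorem to the smooth locus of a singular variety to obtain new projective groups is an idea of Toledo \cite{Tol}. The obstruction to algebraicity is the one in Hironaka's threefolds when $d\ge3$, and the one in Grauert's normal surfaces \cite{Gra} when $d=2$.

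Our examples leave the following open.

\begin{qtn}
Let $X$ be smooth and projective, with $\wt X$ holomorphically convex.
\begin{enumerate}
\item If $X$ is a surface, is $\Sh(X)$ Kähler?
\item If $\pi_1(X)$ is residually finite, is $\Sh(X)$ projective?
\end{enumerate}
\end{qtn}

Bei, Diverio, and Trapani recently asked whether another contraction, the Kähler hyperbolic model of a surface, is always Kähler or projective \cite[Questions 5.21, 5.23]{BDT}. Theorem \ref{thm:Main} does not answer their questions.

\section{A ball quotient containing a rational curve}\label{sec:Ball}

Set $F=\QQ(\sqrt5)$, and let $B$ be the quaternion algebra over $F$ ramified exactly at the inert prime $2$ and at one real place. Fix a maximal order $\cO_B$, and let $\cO_B^1$ be its group of elements of reduced norm one. By Takeuchi \cite{Tak}, $\cO_B^1/\{\pm1\}$ is the $(2,5,5)$ triangle group. Reduction modulo $\sqrt5$ maps $\cO_B^1$ onto $\SL_2(\FF_5)$ by strong approximation. Let $\Delta<\cO_B^1$ be the preimage of the unipotent upper triangular matrices. Since $-1\notin\Delta$, we may regard $\Delta$ as a Fuchsian group.

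\begin{lem}\label{lem:Delta}
The group $\Delta$ has signature $(0;5,5,5,5)$. In particular, it is generated by four elliptic elements, one for each cone point.
\end{lem}

\begin{proof}
The three standard generators of the triangle group have nontrivial image in $\PSL_2(\FF_5)$, since otherwise the image would be cyclic. Consider their action on the $12$ cosets of a subgroup of order $5$. The involution fixes no coset, and each element of order $5$ fixes two. Thus $\Delta$ has four cone points, all of order $5$. Its Euler characteristic is $-\frac{12}{10}=2-2g-\frac{16}{5}$, so $g=0$.
\end{proof}

Now set $K=\QQ(\sqrt{-7})$, in which $2$ splits. Let $D$ be the central division algebra of degree $4$ over $K$ with invariants $\frac14$ and $-\frac14$ at the two primes over $2$, and invariant zero elsewhere.

\begin{lem}\label{lem:Algebra}
There are an embedding $B\otimes_\QQ K\subset D$ and an involution $*$ of the second kind on $D$, of signature $(3,1)$, that restricts to quaternionic conjugation on $B$. In the resulting action on $\BB^3$, the group $\Delta$ preserves a complex geodesic $\Sigma$ and acts on it as the Fuchsian group above.
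\end{lem}

\begin{proof}
Both primes of $K$ over $2$ are inert in $FK$. Thus $D\otimes_KFK$ has invariant $\frac12$ at the two primes over $2$ and zero elsewhere, as does $B\otimes_\QQ K$. It follows that $FK$ embeds in $D$ with centralizer isomorphic to $B\otimes_\QQ K$. The corestriction of $D$ to $\QQ$ is trivial, so $D$ has an involution of the second kind. By \cite[Thm.\ 4.14]{KMRT}, it has one that extends the tensor product of the two conjugations on $B\otimes_\QQ K$.

On $D\otimes_\QQ\RR=M_4(\CC)$, the involution is the adjoint for a hermitian form on $\CC^4$. The idempotents of $F\otimes\RR$ are self-adjoint, so they split $\CC^4$ into orthogonal planes $V_1$ and $V_2$. The form is preserved by $\SL_2(\RR)$ on $V_1$ and by $\mathrm{SU}(2)$ on $V_2$. Hence it is indefinite on $V_1$ and definite on $V_2$, and up to sign it has signature $(3,1)$. The negative lines in $V_1$ form $\Sigma$.
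\end{proof}

Choose a maximal order $\cO$ of $D$ containing $\cO_B$. For $m\ge1$, define
\begin{align*}
\Gamma_0&=\{\gamma\in\cO^\times : \gamma\gamma^*=1\},\\
\Gamma(m)&=\{\gamma\in\Gamma_0 : \gamma\equiv1 \bmod 5^m\cO\},\\
\Gamma_m&=\Delta\,\Gamma(m).
\end{align*}
These are cocompact lattices in $\mathrm U(3,1)$, because $D$ is a division algebra.

\begin{lem}\label{lem:Torsion}
For $m\ge1$, the group $\Gamma_m$ acts faithfully on $\BB^3$. Every nontrivial point stabilizer has order $5$, and a generator acts on the tangent space with eigenvalues $\lambda,\lambda^2,\lambda^3$ for a primitive fifth root of unity $\lambda$. In particular, all fixed points are isolated.
\end{lem}

\begin{proof}
The group $\Gamma(m)$ is torsion-free and $\Gamma_m/\Gamma(m)$ is a $5$-group, so finite subgroups of $\Gamma_m$ are $5$-groups. The only scalars in $\Gamma_0$ are $\pm1$, so the action is faithful. A finite $5$-group in a division algebra is cyclic, and $D$ has no element of order $25$ because $[K(\zeta_{25}):K]>4$. An element of order $5$ generates an extension of $K$ of degree $4$, so its eigenvalues on $\CC^4$ are the four primitive fifth roots of unity. If $\lambda$ is the eigenvalue on the fixed negative line, the eigenvalues on the tangent space are $\lambda^j/\lambda$ for $j=2,3,4$.
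\end{proof}

The algebra $D$ was chosen for the sake of the next result.

\begin{prop}\label{prop:Betti}
For $m\ge1$, the projective threefold $\Gamma_m\backslash\BB^3$ has second Betti number one.
\end{prop}

\begin{proof}
We use two theorems. The first is the $p$-adic uniformization theorem of Rapoport--Zink \cite[Thm.\ 6.50]{RZ} and Varshavsky \cite{Var}. Consider a division algebra of degree $n$ over an imaginary quadratic field, with an involution of the second kind of signature $(n-1,1)$, and with invariants $\pm\frac1n$ over a split prime $p$. Take the Shimura variety of its group of unitary similitudes, with level maximal at $p$ and sufficiently small away from $p$. Then, over $\CC_p$, each connected component is a quotient of Drinfeld's symmetric space of dimension $n-1$ by a torsion-free cocompact lattice in $\PGL_n(\QQ_p)$. The second theorem, due to Schneider and Stuhler \cite[\S5]{SS}, says that such a quotient has the Betti numbers of $\PP^{n-1}$ in all degrees other than $n-1$.

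Apply these with $n=4$ and $p=2$, choosing the level away from $2$ inside the principal congruence subgroup of level $5^m$. A rational similitude in the level subgroup has multiplier $\pm1$, and the signature excludes $-1$. Thus one component of the Shimura variety is $\Gamma'\backslash\BB^3$ with $\Gamma'$ of finite index in $\Gamma(m)$, and it has $b_2=1$. The rational cohomology of $\Gamma_m\backslash\BB^3$ injects into that of this component and contains an ample class.
\end{proof}

Finally, we separate the translates of $\Sigma$ by the usual congruence argument (cf.\ \cite{Ber}).

\begin{lem}\label{lem:Collar}
Given $\rho>0$, for all large $m$ we have $d(\gamma\Sigma,\Sigma)>\rho$ for every $\gamma\in\Gamma_m\ssm\Delta$.
\end{lem}

\begin{proof}
We first check that the decreasing sequence $\Gamma_m$, $m\geq 1$, has intersection $\Delta$. Maximality of $\cO_B$ gives $\cO\cap B=\cO_B$, so $\cO/\cO_B$ is a free abelian group. An element $\gamma$ of the intersection lies in $\cO_B+5^m\cO$ for all $m$. Hence it lies in $\cO_B$, and so in $\cO_B^1$. It is congruent modulo $5\cO_B$ to an element of $\Delta$, so $\gamma\in\Delta$.

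Since $\Delta$ acts cocompactly on $\Sigma$, the elements $\gamma\in\Gamma_0$ with $d(\gamma\Sigma,\Sigma)\le\rho$ form finitely many double cosets $\Delta\gamma\Delta$. For large $m$, each of these other than $\Delta$ is disjoint from $\Gamma_m$.
\end{proof}

\section{An infinite quotient and a cyclic cover}\label{sec:Quotient}

Our first goal is to show that the normal closure of $\Delta$ has infinite index in $\Gamma_m$ for large $m$. We use the following theorem.

\begin{thm}[{\cite[Thm.\ 5.3]{DGO}}]\label{thm:DGO}
Let a group $\Gamma$ act by isometries on a $\delta$-hyperbolic geodesic space $\cX$, with $\delta>0$. Let $\mathcal C\subset\cX$ be an invariant set whose points are at mutual distance at least $200\delta$. For $c\in\mathcal C$, let $G_c<\Gamma$ fix $c$, with $G_{\gamma c}=\gamma G_c\gamma^{-1}$. Suppose that whenever $g\in G_c\ssm\{1\}$ and
\begin{equation}\label{eq:Rotating}
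d_\cX(x,c),\ d_\cX(y,c)\in[20\delta,40\delta],\qquad d_\cX(gx,y)\le15\delta,
\end{equation}
every geodesic from $x$ to $y$ contains $c$. Then the subgroup generated by all the $G_c$ is the free product of some of them.
\end{thm}

The hypothesis will follow from the fact that fixed points are isolated.

\begin{lem}\label{lem:Segment}
There is a constant $a_0$ such that, for all $x\in\BB^3$ and $g\in\Delta\ssm\{1\}$, the geodesic segment $[x,gx]$ passes within $a_0$ of $\Sigma$.
\end{lem}

\begin{proof}
Orthogonal projection to $V_1$ induces a $\Delta$-equivariant map $\mathrm{pr}:\BB^3\to\Sigma$ that extends continuously to the closures. Suppose that the distance from $[x_n,g_nx_n]$ to $\Sigma$ tends to infinity. After conjugating in $\Delta$, we may assume that $\mathrm{pr}(x_n)$ stays in a compact subset of $\Sigma$. The segments leave every compact set, so along a subsequence $x_n$ and $g_nx_n$ converge to the same point $\xi\in\partial\BB^3$, and $\mathrm{pr}(\xi)\in\Sigma$.

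Both $\mathrm{pr}(x_n)$ and $g_n\mathrm{pr}(x_n)$ converge to $\mathrm{pr}(\xi)$. By discreteness we may assume that $g_n=g$ is constant. Then $g$ fixes the ray from $\mathrm{pr}(\xi)$ to $\xi$, contradicting Lemma \ref{lem:Torsion}.
\end{proof}

\begin{prop}\label{prop:Infinite}
For all large $m$, the group $\Gamma_m/\langle\langle\Delta\rangle\rangle$ is infinite.
\end{prop}

\begin{proof}
Choose $\delta_0$ so that geodesic triangles in $\BB^3$ are $\delta_0$-thin, and set $a=a_0+\delta_0+1$. Let $Q$ be the closed $a$-neighborhood of $\Sigma$, which is convex. For large $m$, the distinct $\Gamma_m$-translates of $Q$ are at distance at least $1$ from each other. Let $\cX$ be the length space obtained by collapsing each translate to a point, which we call an apex.

The distances between translates of $Q$ are attained and form a closed discrete set. The same is true of the distances from a given point to these translates. Hence $\cX$ is geodesic. It is uniformly quasi-isometric to the space obtained by coning off the translates. Coning off uniformly quasiconvex subsets of a hyperbolic space gives a uniformly hyperbolic space \cite[Prop.\ 2.6]{KapRafi}. Thus $\cX$ is $\delta$-hyperbolic for some $\delta\ge1$ that does not depend on $m$. By Lemma \ref{lem:Collar}, for large $m$ the apices are at mutual distance at least $200\delta$. Assign the group $\gamma\Delta\gamma^{-1}$ to the apex of $\gamma Q$.

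Let $c$ be the apex of $Q$, and let $g,x,y$ satisfy \eqref{eq:Rotating}. The other apices are far from $c$, so $d_\cX(x,c)=d(x,Q)$ and $d_\cX(y,c)=d(y,Q)$. A shortest path in $\cX$ from $gx$ to $y$ meets no apex. It is therefore the segment $[gx,y]$ of $\BB^3$, and this segment misses $Q$. By Lemma \ref{lem:Segment} and thinness of the triangle with vertices $x,gx,y$, the segment $[x,y]$ passes within $a_0+\delta_0<a$ of $\Sigma$. Consequently
\[
d(x,y)>d(x,Q)+d(y,Q)\ge d_\cX(x,y).
\]
So every geodesic of $\cX$ from $x$ to $y$ contains an apex. Its length is at most $80\delta$, so that apex is $c$.

By Theorem \ref{thm:DGO}, $\langle\langle\Delta\rangle\rangle$ is a free product of conjugates of $\Delta$. Its rational homology therefore vanishes in degree $6$. This fails for every finite index subgroup of $\Gamma_m$, so the index is infinite.
\end{proof}

Fix such an $m$, and write $\Gamma=\Gamma_m$ and $G=\Gamma/\langle\langle\Delta\rangle\rangle$. We now realize $G$ by a smooth threefold. Curves are reduced and projective, but may be reducible.

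\begin{prop}\label{prop:W}
There are a smooth projective threefold $W$ with $\pi_1(W)\cong G$, a connected curve $Z_W\subset W$, and a smooth irreducible curve $E\subset W$ meeting $Z_W$, such that:
\begin{enumerate}
\item $\pi_1(Z_W)\to\pi_1(W)$ is trivial, and $\pi_1(E)\to\pi_1(W)$ is onto;
\item a line bundle on $W$ of degree zero on every component of $Z_W$ has degree zero on $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $M=\Gamma\backslash\BB^3$. By Lemma \ref{lem:Torsion}, it has finitely many singular points, all of type $\frac15(1,2,3)$, and $\pi_1(M_{\mathrm{reg}})=\Gamma$. The translates of $\Sigma$ are disjoint, so $\Delta\backslash\Sigma\cong\PP^1$ maps bijectively onto a curve $R\subset M$. This curve passes through four singular points.

Let $\mu:M'\to M$ be a projective toric resolution of these four points, leaving the others alone. Each exceptional fiber has a simply connected neighborhood. Van Kampen's theorem and Lemma \ref{lem:Delta} then give $\pi_1(M'_{\mathrm{reg}})=G$. The strict transform $R'$ of $R$ is a topological sphere meeting each exceptional fiber in one point. Hence $\pi_1(\mu^{-1}(R))$ has trivial image in $G$.

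Choose a connected curve $Z_0\subset\mu^{-1}(R)$ containing $R'$ and enough contracted curves to span the numerical classes of all contracted curves. Let $L$ be a divisor on $M'$ of degree zero on every component of $Z_0$. Both $M$ and $M'$ are $\QQ$-factorial, and the negativity lemma gives $L=\mu^*\mu_*L$. Since $\mu_*L\cdot R=0$ and $b_2(M)=1$ by Proposition \ref{prop:Betti}, we conclude that $L$ is numerically trivial.

It remains to remove the other singular points. Let $L_0$ be the sum of $K_{M'}$ and a sufficiently ample Cartier divisor, so that $5L_0$ is very ample. Take a general $\Theta\in|5L_0|$, and let
\[
p:W=\operatorname{Spec}_{M'}\bigoplus_{i=0}^{4}\cO_{M'}(-iL_0)\longrightarrow M'
\]
be the associated cyclic cover. Over a singular point, $p$ is the canonical cover. The local group acts on the determinant of the tangent space by $\lambda^6\ne1$, so this cover is smooth. Thus $W$ is smooth.

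The Lefschetz theorem for general hyperplane sections of smooth quasiprojective varieties \cite[Part II, \S1.2]{GM} gives $\pi_1(\Theta)\cong\pi_1(M'_{\mathrm{reg}})$. The reduced preimage of $\Theta$ is an ample divisor on $W$ isomorphic to $\Theta$. Removing finitely many points does not change $\pi_1(W)$, so $p$ induces an isomorphism $\pi_1(W)\cong G$.

Set $Z_W=p^{-1}(Z_0)$. Its fundamental group has trivial image in $G$. It is connected because $Z_0$ meets $\Theta$, over which $p$ is totally ramified. Let $E$ be the preimage of the intersection of two general hyperplane sections of $M'$ through a point of $Z_0\ssm\Theta$. By the Bertini and Lefschetz theorems, $E$ is smooth and connected and $\pi_1(E)\to\pi_1(W)$ is onto. This proves (1).

Suppose that $L_W$ has degree zero on every component of $Z_W$. The sum of its five Galois translates is the pullback of a divisor $L$ on $M'$, and $L$ has degree zero on every component of $Z_0$. So $L$ is numerically trivial. Since $E$ is Galois invariant, $5L_W\cdot E=p^*L\cdot E=0$.
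\end{proof}

\section{Complete intersections}\label{sec:CI}

We first replace $Z_W\cup E$ by a nodal curve. Pick $z_0\in Z_W\cap E$. Choose a finite set $\Xi\subset Z_W$ that contains $z_0$, every point lying on two components of $Z_W$, and at least one point of each component. For each $z\in\Xi$, take two elliptic curves $T_z$ and $T_z'$. Form the disjoint union of these curves, the normalization of $Z_W$, and $E$. Then glue distinct points of $T_z$ to:
\begin{itemize}
\item each point over $z$ in the normalization of $Z_W$;
\item one point of $T_z'$;
\item the point $z_0$ of $E$, if $z=z_0$.
\end{itemize}
The result is a nodal curve $C=Z\cup E$ with smooth components, where $Z$ is connected and meets $E$ in one point. There is a natural morphism $g:C\to W$ that contracts $T_z\cup T_z'$ to $z$, and $g(Z)=Z_W$.

Let $\cL$ be a line bundle of large degree on every component of $C$, so that it defines an embedding $\phi:C\to\PP^r$. We choose the gluing points on the elliptic curves, and the restrictions of $\cL$ to them, to be very general. This ensures:
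\begin{itemize}
\item[$(*)$] For $T=T_z$ or $T_z'$, the classes of $\cL|_T$ and of the nodes of $C$ on $T$ are linearly independent in $\Pic(T)\otimes\QQ$.
\end{itemize}

Fix $d\ge2$ and an abelian variety $A$ of dimension $2d+1$. Use $(g,\phi,0)$ to embed $C$ in
\[
P=W\times\PP^r\times A.
\]
Let $H$ be very ample on $P$. Take $k$ so large that $\cI_C((k-1)H)$ is globally generated and $K_P+kH$ is very ample. We define $X\subset P$ to be the zero locus of $c=\dim P-d$ very general sections of $\cI_C(kH)$, and write $f:X\to A$ for the projection.

\begin{lem}\label{lem:X}
The variety $X$ is smooth of dimension $d$, with ample canonical divisor and $\pi_1(X)\cong G\times\pi_1(A)$. Moreover, $f^{-1}(0)=C$ as a set, and $f$ is an injective immersion on $X\ssm C$.
\end{lem}

\begin{proof}
Let $X_j$ be the zero locus of the first $j\le c$ sections. It is smooth away from $C$ by Bertini's theorem. At a smooth point of $C$, the differentials of the sections are general vectors in a space of dimension $\dim P-1$. They are dependent in codimension $\dim P-j\ge2$, so this happens at no point of the curve. At each of the finitely many nodes, they are general vectors in a space of dimension $\dim P-2\ge j$. Thus each $X_j$ is a smooth ample divisor in $X_{j-1}$. Adjunction and the Lefschetz theorem give the first sentence.

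The fibers of $P\to A$ have dimension $e=r+3$, and $c=e+d+1$. As $c>e$, we have $f^{-1}(0)=C$. The subschemes of length two of $P\ssm C$ that lie in a fiber form a family of dimension $2e+2d+1<2c$. Each of them imposes two conditions on sections of $\cI_C(kH)$, so none of them lies in $X$.
\end{proof}

By Proposition \ref{prop:W}(1), the image of $\pi_1(Z)$ in $\pi_1(X)$ is trivial and that of $\pi_1(E)$ is infinite. The next result shows that line bundles cannot see this difference.

\begin{prop}\label{prop:Pic}
Let $L$ be a line bundle on $X$. Suppose that $d\ge3$ and $L$ has degree zero on every component of $Z$, or that $d=2$ and $L$ is trivial on every component of $Z$. Then $L\cdot E=0$.
\end{prop}

\begin{proof}
We claim that $L$ is the restriction of a line bundle on $P$. For $d\ge3$, this is the Grothendieck--Lefschetz theorem.

For $d=2$, we use the Noether--Lefschetz theorem of Ravindra and Srinivas \cite[Thm.\ 1]{RS} in the following form. If $V$ is a normal projective threefold with rational singularities, $\cO_V(1)$ is very ample, and $\omega_V(1)$ is globally generated, then $\Cl(V)$ restricts isomorphically onto the class group of a very general hyperplane section.

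Let $\pi:V\to X_{c-1}$ be the blowup of $C$. Its only singularities are ordinary double points over the nodes of $C$, and its exceptional divisor $\mathcal E$ is a $\PP^1$-bundle over $C$. The sections of $\cI_C(kH)$ embed $V$ with hyperplane class $k\pi^*H-\mathcal E$. The divisor
\[
K_V+k\pi^*H-\mathcal E=\pi^*(K_{X_{c-1}}+kH)
\]
is globally generated. The hyperplane section given by the last equation of $X$ is the strict transform of $X$. It is isomorphic to $X$, since $C$ is a Cartier divisor on $X$. Hence $\Pic(X)$ is generated by $\Pic(P)$ and the components $Y$ of $C$, and we can write
\[
L=L_P|_X\otimes\cO_X\Big(\sum a_YY\Big).
\]

Let $T=T_z$ or $T_z'$. Every line bundle on $P$ restricts to a power of $\cL|_T$. So does $\cO_X(T)|_T=\omega_X^{-1}|_T$, because $\omega_X$ comes from $P$. Since $L|_T$ is trivial, $(*)$ gives $a_Y=0$ for every other component $Y$ that meets $T$. Every component of $C$ arises in this way for some $T$, and the claim follows.

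In either case, $L|_C$ is therefore the restriction of a line bundle $L_W\boxtimes\cO(n)$ on $W\times\PP^r$. Taking the degree on $T_z$ gives $n=0$. Then $L_W$ has degree zero on every component of $Z_W$, and $L\cdot E=0$ by Proposition \ref{prop:W}(2).
\end{proof}

\begin{rem}
The stronger hypothesis for $d=2$ is needed. In that case $C$ has negative definite intersection matrix, so there is no numerical relation between $E$ and the components of $Z$. The elliptic curves were inserted to supply an obstruction in $\Pic^0$ instead.
\end{rem}

\section{The Shafarevich variety of $X$}\label{sec:Sh}

We begin by contracting $Z$ analytically.

\begin{lem}\label{lem:Contract}
There is a holomorphic map $\sigma:X\to S$ onto a compact normal complex space that contracts $Z$ to a point and is an isomorphism elsewhere.
\end{lem}

\begin{proof}
Let $U$ be the preimage under $f$ of a small ball $U_0$ about $0$, which we shrink as needed. Pick $x\in E\ssm Z$. A germ of a hypersurface transverse to $E$ at $x$ defines a closed divisor $J\subset U$ with $J\cap C=\{x\}$, and $J$ is finite over $U_0$. The exact sequences
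\[
0\to\cO_U((n-1)J)\to\cO_U(nJ)\to\cO_J(nJ)\to0
\]
give surjections $R^1f_*\cO_U((n-1)J)\to R^1f_*\cO_U(nJ)$. These coherent sheaves are supported at $0$, so the surjections are isomorphisms for large $n$. Then $f_*\cO_U(nJ)\to f_*\cO_J(nJ)$ is onto, and $\cO_U(nJ)$ has a section that does not vanish on $J$.

Dividing this section by the canonical one gives a holomorphic map $u:U\to\PP^1$ with poles exactly along $J$. It is constant on $Z$ and nonconstant on $E$. The Stein factorization of the proper map $(f,u):U\to U_0\times\PP^1$ therefore contracts exactly $Z$. Gluing it to $X\ssm Z$ gives $S$.
\end{proof}

\begin{prop}\label{prop:Convex}
The universal cover $\wt X$ is holomorphically convex, and $\sigma$ is the map $X\to\Sh(X)$.
\end{prop}

\begin{proof}
The covering $\wt X\to X$ is trivial over a neighborhood of $Z$. Contracting all lifts of $Z$ gives a covering $\wt S\to S$ and a proper map $\wt X\to\wt S$ with connected fibers. It suffices to show that $\wt S$ is Stein, for then it is the Cartan--Remmert reduction of $\wt X$.

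Write $A=\CC^{2d+1}/\Lambda$. The map $f$ descends to $S$. Set $S_1=S\times_A\CC^{2d+1}$, so that $\wt S$ covers $S_1$ and the projection $z:S_1\to\CC^{2d+1}$ is proper. Over each point of $\Lambda$, the fiber is a copy of $\sigma(E)$, which is homeomorphic to $E$. Away from these fibers, $S_1$ is smooth and $z$ is an immersion, by Lemma \ref{lem:X}.

Fix $b>0$, and let $U_b\subset S_1$ be the set where $|z|^2<b$. Choose polynomials $h_j$ whose common zeros are the finitely many points of $\Lambda$ with $|z|^2<b$. Choose a smooth convex nondecreasing function $\eta\ge0$ on $[0,b)$ that tends to infinity at $b$ and such that $\eta(|z|^2)$ vanishes at these points. Then
\[
t=(1+|z|^2)\sum_j|h_j(z)|^2+\eta(|z|^2)
\]
is a proper function on $U_b$. It vanishes exactly on the copies of $\sigma(E)$ and is strictly plurisubharmonic elsewhere. No component of the preimage of $\sigma(E)$ in $\wt S$ is compact, because $\pi_1(E)$ has infinite image. By Proposition \ref{prop:Stein}, the preimage $\wt U_b\subset\wt S$ of $U_b$ is Stein.

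For $b<b'$, the set $\wt U_b$ is a sublevel set of the plurisubharmonic function $|z|^2$ on $\wt U_{b'}$, so it is Runge there \cite{Nar}. An increasing union of Stein spaces, each Runge in the next, is Stein \cite{Ste}. Thus $\wt S$ is Stein.
\end{proof}

The following completes the proof of Theorem \ref{thm:Main}.

\begin{prop}\label{prop:NotAlg}
The space $S$ is not the analytic space of an algebraic variety. If $d\ge3$, the class of $\sigma(E)$ in $H_2(S,\QQ)$ is zero, and $S$ is not Kähler.
\end{prop}

\begin{proof}
Suppose that $S$ is an algebraic variety. It is complete, so $\sigma$ is a morphism. The curve $\sigma(E)$ passes through the point $\sigma(Z)$. On an affine neighborhood of this point, choose a regular function that is nonconstant along $\sigma(E)$. Its pullback is a rational function on $X$ that is regular near $Z$ and nonconstant on $E$. The polar divisor $L$ of this function is disjoint from $Z$. It meets $E$ but does not contain it. So $\cO_X(L)$ is trivial on $Z$ and has positive degree on $E$, contradicting Proposition \ref{prop:Pic}.

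If $d\ge3$, Proposition \ref{prop:Pic} says that $E$ is numerically equivalent to a rational combination of the components of $Z$. For $1$-cycles on a smooth complex projective variety, numerical and rational homological equivalence agree. Hence $\sigma_*[E]=0$. A Kähler class on $S$ would have positive degree on $\sigma(E)$, so there is none.
\end{proof}

\section*{Appendix A: Coverings of $1$-convex spaces}
\renewcommand{\thethm}{A.\arabic{thm}}
\setcounter{thm}{0}

Here we prove the criterion used in \S\ref{sec:Sh}. For manifolds, results of this kind are due to Napier \cite{Nap} and Col\c{t}oiu \cite{Col}. We claim no novelty for the version below, and include a proof because our space is singular. The use of chains of bump functions follows Demailly \cite{Dem}. We abbreviate plurisubharmonic to psh.

\begin{prop}\label{prop:Stein}
Let $U$ be a reduced complex space and $t:U\to[0,\infty)$ a smooth proper function. Suppose that $Y=t^{-1}(0)$ is a locally irreducible curve, that $U\ssm Y$ is a manifold, and that $t$ is strictly psh on $U\ssm Y$. Let $q:\wt U\to U$ be a covering with countable fibers such that no component of $q^{-1}(Y)$ is compact. Then $\wt U$ is Stein.
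\end{prop}

\begin{proof}
We construct a locally finite cover of $\wt U$ by compact sets $K_i$, and smooth functions $\beta_i\ge0$ with locally finite supports, indexed by a well-ordered set, such that:
\begin{itemize}
\item[(a)] $\beta_i$ is positive and strictly psh near $K_i$;
\item[(b)] $\beta_i$ is psh near $K_j$ for all $j<i$.
\end{itemize}
Given these, fix a continuous exhaustion of $\wt U$. By (a), we can inductively choose $c_i>0$ so that, near $K_i$, the sum $\sum_{j\le i}c_j\beta_j$ is strictly psh and exceeds this exhaustion. By (b), $\sum c_i\beta_i$ is a strictly psh exhaustion, so $\wt U$ is Stein by Narasimhan's theorem \cite{Nar}.

Fix a smooth convex function $\chi$ that vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$.

\smallskip
\emph{Functions near $Y$.} The curve $Y$ is homeomorphic to its normalization. Triangulate it finely, and let $\tau,\tau'$ be triangles with a common edge. Choose a closed disk $D_1\subset Y$ with $\tau\cup\tau'$ in its interior, and a slightly larger open disk $D_2$. Choose an open set $O\subset U$ with $O\cap Y=D_2$ over which $q$ is trivial. Let $y$ be an interior point of $\tau'$.

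The complement of $\tau\cup\partial D_1$ in $D_2\ssm\{y\}$ has no relatively compact component. Runge's theorem thus gives a holomorphic function $h$ on the normalization of $D_2\ssm\{y\}$ with $|h|>1$ on $\tau$ and $|h|<1$ on $\partial D_1$. We may require $h$ to be constant to high order at the singular points, so that it is holomorphic on $D_2\ssm\{y\}$ itself. This curve is Stein, so it has a Stein neighborhood $O'$ in $O\ssm\{y\}$ \cite{Siu}, to which $h$ extends. Adding a small strictly psh function to $|h|^2-1$ gives a strictly psh function $\ell$ on $O'$ that is positive on $\tau$ and negative on $\partial D_1$.

Take a cutoff $\theta\ge0$ with compact support in $O'$, equal to $1$ near $D_1\ssm\operatorname{int}\tau'$, and such that $\ell<0$ on $(Y\ssm D_1)\cap\operatorname{supp}\theta$. Then
\[
\beta_{\tau\tau'}=\theta\,\chi(\ell)
\]
is supported in $O$, is psh near $Y\ssm\operatorname{int}\tau'$, and is positive and strictly psh near $\tau$.

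There are finitely many pairs $(\tau,\tau')$. Give each triangle $\tau$ a connected compact neighborhood $K_\tau$ so small that the following holds for every pair: $K_\tau$ and $K_{\tau'}$ lie in the corresponding set $O$, the function $\beta_{\tau\tau'}$ is positive and strictly psh near $K_\tau$, and it is psh near $K_\upsilon$ for every triangle $\upsilon\ne\tau'$. Each lift $\wt\tau$ of $\tau$ determines a lift of $K_\tau$. Choose $\epsilon>0$ so that the $K_\tau$ cover $\{t\le\epsilon\}$, and let $K_{\wt\tau}$ be the part of this lift over $\{t\le\epsilon\}$.

The adjacency graph of the lifted triangles is locally finite, and its components are infinite. Exhaust it by finite sets $\emptyset=\mathcal F_0\subset\mathcal F_1\subset\cdots$ whose complements have only infinite components. List the sets $\mathcal F_n\ssm\mathcal F_{n-1}$ in turn. Within each, list the triangles by decreasing distance to the complement of $\mathcal F_n$, measured along paths that avoid $\mathcal F_{n-1}$. In this order, every $\wt\tau$ has a later neighbor $\wt\tau'$.

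Let $\beta_{\wt\tau}$ be the lift of $\beta_{\tau\tau'}$ to the sheet over $O$ containing $\wt\tau\cup\wt\tau'$, extended by zero. It is psh near $K_{\wt\upsilon}$ for all $\wt\upsilon\ne\wt\tau'$. So (a) and (b) hold for this part of the family.

\smallskip
\emph{Functions away from $Y$.} Suppose that $t(x)\ge\epsilon$. Take a small coordinate ball $V\subset U\ssm Y$ about $x$. Take a smooth $\theta\ge0$ with compact support in $V$ and $\theta(x)>0$, so small that $t+\theta$ is strictly psh on $V$. Choose a number $s$ with $t(x)<s<t(x)+\theta(x)$, and a cutoff $\theta'\ge0$ with compact support in $V$ that equals $1$ near $\operatorname{supp}\theta$. Then
\[
\beta=\theta'\,\chi(t+\theta-s)
\]
agrees with $\chi(t+\theta-s)$ on $\{t<s\}$, so it is psh there. It is positive and strictly psh near a compact neighborhood $K\subset V\cap\{t<s\}$ of $x$.

Choose a sequence of such points so that the sets $K$ cover $\{t\ge\epsilon\}$ and the balls $V$ are locally finite. Only finitely many of the numbers $s$ lie below any bound, so we may list the points with $s$ nondecreasing. Lift each pair $(K,\beta)$ separately to each sheet over $V$. Place these lifts after all the lifted triangles, ordered first by the point and then by an enumeration of the sheets. Property (a) is clear. Every compact set preceding a given lift lies over its set $\{t<s\}$, which gives (b).
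\end{proof}

\end{document}
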